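\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\hh}{\mathfrak h}
\newcommand{\sca}{\mathfrak a}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\one}{\mathbf 1}
\begin{document}
\title[1D Focusing NLS from 3D with Negative Scattering Length]{Focusing Quantum Many-body Dynamics in the Gross--Pitaevskii Scaling: The Derivation of the 1D Cubic Nonlinear Schr\"odinger Equation from 3D with Negative Scattering Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ bosons in a 3D harmonic waveguide of frequency $\omega$, with the pair interaction $(N\omega)^2V(N\omega\,\cdot)$. This is the Gross--Pitaevskii scaling $\beta=1$. The potential $V$ is bounded, radial and compactly supported. It may be purely attractive and may bind any number of dimers, and we assume no stability. We derive the 1D cubic NLS for all times, with a coupling given by the scattering length of $V$, which may be negative. If $V$ has no two- or three-body state at zero energy, the result holds whenever $N,\omega\to\infty$ with $\omega$ polynomially bounded in $N$. We also prove that strong confinement removes the three-body hypothesis. The proof uses no energy estimate. We construct an approximate $N$-body wave function which contains the outgoing atom--dimer waves of three-body recombination.
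\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In a Bose--Einstein condensate almost all particles share one wave function. That function is expected to solve a cubic nonlinear Schr\"odinger equation (NLS), with a coefficient proportional to the scattering length of the interaction. Experiments can make the scattering length negative. The condensate may then collapse \cite{Don}, but in a cigar-shaped trap it survives and forms bright solitons \cite{Kha,Str}, as the 1D focusing NLS predicts.

Write $r=(x,z)\in\R^{2+1}$. Chen and Holmer \cite{CH2} modelled the soliton experiments by
\begin{equation}\label{H}
H_{N,\omega}=\sum_{j=1}^N\bigl(-\Delta_{r_j}+\omega^2|x_j|^2\bigr)+\sum_{i<j}(N\omega)^{3\beta-1}V\bigl((N\omega)^\beta(r_i-r_j)\bigr).
\end{equation}
They derived the 1D focusing NLS for $\beta<3/7$, with $\omega$ between two powers of $N$. Their lower bound $\omega\gtrsim N^{\beta/(1-\beta)}$ gives $H_{N,\omega}-2N\omega\geq-CN$, on which their energy estimates rest. However, only $\beta=1$ describes a fixed interatomic potential in microscopic units, and only then does the coupling depend on the scattering length of $V$ rather than on $\int V$. The experiments thus pose the following problem.

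\begin{problem}\label{P}
Let $\beta=1$ and let $V$ have negative scattering length. Show that condensation persists under \eqref{H} and that the condensate solves the 1D focusing cubic NLS.
\end{problem}

Stability is not available here. A potential with negative scattering length always binds clusters \cite{Sei}, and a bound cluster has energy of order $-(N\omega)^2$. Potentials between alkali atoms bind even pairs. The gas is only metastable, and one has to show that it does not find these states on the time scale of the NLS.

From now on $\beta=1$, and $V$ is real, bounded, radial and compactly supported. An \emph{$n$-body zero-energy state} is a nonzero, symmetric, translation invariant solution of
\[
\Bigl(-\sum_{j\leq n}\Delta_j+\sum_{i<j\leq n}V(r_i-r_j)\Bigr)u=0,\qquad u\in\dot H^1(\R^{3(n-1)}).
\]
If there is none for $n=2$, then $(-2\Delta+V)f_0=0$ has a radial solution equal to $1-\sca/|r|$ for large $|r|$. The number $\sca\in\R$ is the scattering length. Let $h(x)=\pi^{-1/2}e^{-|x|^2/2}$ and $h_\omega(x)=\omega^{1/2}h(\omega^{1/2}x)$. Since $8\pi\sca\int h^4=4\sca$, the expected limit is
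\begin{equation}\label{NLS}
i\partial_t\phi=-\partial_z^2\phi+4\sca|\phi|^2\phi,\qquad\phi(0)=\phi_0 .
\end{equation}
Let $\gamma^{(n)}_{N,\omega}(t)$ be the $n$-particle marginal density of $\psi_{N,\omega}(t)=e^{-itH_{N,\omega}}\psi_{N,\omega}(0)$.

\begin{theorem}[main theorem]\label{T1}
There is an absolute constant $v_0$ with the following property. Assume that $V$ has no two-body zero-energy state. Fix $v<\infty$, let $1\leq\omega\leq N^v$, and assume one of the following:
\begin{itemize}
\item[(i)] $V$ has no three-body zero-energy state;
\item[(ii)] $\omega\geq N^{v_0}$.
\end{itemize}
Let $\phi_0$ be a normalized Schwartz function and $\psi_{N,\omega}(0)=(h_\omega\otimes\phi_0)^{\otimes N}$. Then for all $n\geq1$ and $T>0$,
\[
\sup_{0\leq t\leq T}\operatorname{Tr}\Bigl|\gamma^{(n)}_{N,\omega}(t)-|h_\omega\otimes\phi(t)\ra\la h_\omega\otimes\phi(t)|^{\otimes n}\Bigr|\leq C\bigl(\omega^{-1/4}+N^{-1/40}\bigr).
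\]
The constant depends on $V,v,n,T$ and finitely many Schwartz seminorms of $\phi_0$.
\end{theorem}

Correlated data are covered as well. We describe them by an excitation vector, as in \cite{LNSS}.

\begin{theorem}\label{T2}
Let $N,\omega\to\infty$ under the hypotheses of Theorem \ref{T1} on $V$, $\omega$ and $\phi_0$. Let $(\Upsilon_m)_{m\geq0}$ be a unit vector in the bosonic Fock space over $\{\phi_0\}^\perp\subset L^2(\R)$, and suppose that the normalized initial data satisfy
\[
\Bigl\|\psi_{N,\omega}(0)-h_\omega^{\otimes N}\otimes\sum_{m\leq N}\frac{a^*(\phi_0)^{N-m}}{\sqrt{(N-m)!}}\Upsilon_m\Bigr\|\to0 .
\]
Then the trace norm in Theorem \ref{T1} tends to zero, uniformly on $[0,T]$.
\end{theorem}

The spectral hypotheses are generic. For any $V$, the zero-energy states of $\lambda V$ for different $\lambda$ are orthogonal in $\dot H^1$. Hence $\lambda V$ satisfies both hypotheses for all but countably many $\lambda\in\R$, however deep the well. By Hardy's inequality they also hold whenever $\sup|r|^2V_-(r)<1/3$. If such a $V$ is nonpositive and nonzero, then $\sca<0$. For $\sca<0$ one can take $\phi$ to be the bright soliton of \eqref{NLS}.

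To our knowledge, these are the first results on Problem \ref{P}. The defocusing theory in the Gross--Pitaevskii scaling goes back to Erd\H os, Schlein and Yau \cite{ESY}, and the ground state in a cigar-shaped trap was analyzed by Lieb, Seiringer and Yngvason \cite{LSY}. The closest dynamical result at $\beta=1$ is due to Bo{\ss}mann and Teufel \cite{BT}, building on \cite{Bo}. They obtain the defocusing 1D equation for $V\geq0$ and $\omega\geq N^{5+}$, and they suggest that the condition on the rate of confinement can be removed. Theorem \ref{T1}(i) allows $\omega$ to grow arbitrarily slowly, and it includes the experimental range $\omega\sim N$. Without confinement, Jeblick and Pickl \cite{JP} allow a small negative part at $\beta=1$, under conditions which force $H_N\geq-CN$ and $\sca\geq0$.

Focusing equations have been derived in 3D for small $\beta$ \cite{Pi1,Cho}, in 1D and 2D \cite{CH1,NN,Re}, and from 3D to 2D \cite{Sh}. Bo{\ss}mann, Dietze and Nam \cite{BDN} treated unstable 2D gases by a norm approximation, and we follow them in using norm convergence as a substitute for stability. For $V\geq0$, norm approximations in 3D are known for $\beta<1$ \cite{BNNS} and $\beta=1$ \cite{COS}.

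Our theorems have limitations. The data are more special than the asymptotically factorized states of bounded energy in \cite{CH2,BT}. We do not treat superpolynomial $\omega$, and we do not know whether the three-body hypothesis is needed when $\omega<N^{v_0}$.

\subsection{Organization of the Paper}
In \S\ref{S2} we reduce Theorem \ref{T1} to the construction of an approximate solution. It has three ingredients.

The first, in \S\ref{S3}, is a Jastrow factor \cite{Ja} which trades $V$ for a soft potential, in the spirit of Pickl \cite{Pi2}. It leaves a three-body error of size $N^{1/2}$. The second, in \S\ref{S4}, removes this error by solving the three-body equation at zero energy with Faddeev's method \cite{Fa}. When dimers exist, zero lies in the atom--dimer continuum and the solution radiates, as described in the physics literature by Zhu and Tan \cite{ZT}. The third, in \S\ref{S5}, is a quasi-free state for the soft potential, as in \cite{GMM}.

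We estimate the error in \S\ref{S6}. We cut off the outgoing waves at the radius of the waveguide, which costs $\omega^{-1/4}$. The confinement then makes four-body collisions negligible, so no spectral information on four or more particles is needed. In \S\ref{S7} we show that the trap detunes zero-energy trimers, which gives case (ii). Theorem \ref{T2} is proved in the appendix.

\section{Proof of the Main Theorem}\label{S2}

We may assume that $N$ and $\omega$ are large. All estimates are uniform on $[0,T]$. Set
\begin{gather*}
L=N\omega,\quad\ell=N^{-3/10},\quad\sigma=\min(\ell,\omega^{-1/2}),\quad\kappa=\sigma\omega,\quad R=N\omega^{1/2},\quad R_1=N^{11/20},\\
\vol(\delta)=\delta\min(\delta^2,\omega^{-1}),\qquad\nu=(L\vol(\ell))^{-1},\qquad\epsilon=\omega^{-1/4}+N^{-1/40}.
\end{gather*}
Here $L$ is both the density of the gas and the inverse range of $V_L=L^2V(L\,\cdot)$, and $R$ is the radius of the waveguide in units of that range. We have $N^{-1}\leq\nu\leq N^{-1/10}$ and $L\sigma\geq N^{7/10}$. We fix a radial cutoff $\chi$, equal to $1$ on the unit ball and supported in the ball of radius $2$. Put
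\[
D=\nabla+\omega(x,0),\qquad\hh=D^*D=-\Delta+\omega^2|x|^2-2\omega,\qquad H=H_{N,\omega}-2N\omega .
\]

\begin{itemize}
\item[Step I] (Two bodies). In \S\ref{S3} we construct a pair function $f$ and a soft potential $W$ with $|W|\ls\nu$. Let $H_W$ be $H$ with $V_L$ replaced by $W$.

\item[Step II] (Three bodies). In \S\ref{S4} we solve the three-body equation whose source is generated by $f$.

\item[Step III] (Reference state). In \S\ref{S5} we construct a normalized $\varphi(t)\in L^2(\R^3)$ and a symmetric $\Psi(t)$ with $\Psi(0)=\psi_{N,\omega}(0)$. With $\mathcal E=(H_W-i\partial_t)\Psi$, they satisfy
\begin{equation}\label{ref}
\|\mathcal E\|\ls N^{-1/20},\quad\sum_j\bigl\|(1-|\varphi\ra\la\varphi|)_j\Psi\bigr\|^2\ls1,\quad\|\varphi-h_\omega\otimes\phi\|\ls\epsilon .
\end{equation}
In particular $\|\Psi(t)\|=1+O(N^{-1/20})$.

\item[Step IV] (Approximate solution). In \S\S\ref{S6}--\ref{S7} we prove the following.
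\end{itemize}

\begin{theorem}\label{T3}
There are $\tilde\Psi(t)$ in the domain of $H$ and $c(t)\in\mathbb C$ such that
\[
\|\tilde\Psi-\Psi\|\ls\epsilon,\qquad\|(H-i\partial_t-c(t))\tilde\Psi\|\ls\epsilon .
\]
\end{theorem}

\begin{itemize}
\item[Step V] (Conclusion). Theorem \ref{T3} gives $\|\tilde\Psi\|=1+O(\epsilon)$ and $\partial_t\log\|\tilde\Psi\|=-\operatorname{Im}c+O(\epsilon)$. Hence $\int_0^t\operatorname{Im}c=O(\epsilon)$. Duhamel's formula for $e^{-i\int_0^tc}\tilde\Psi$ and the unitarity of $e^{-itH}$ then yield
\[
\|\psi_{N,\omega}(t)-e^{i\vartheta(t)}\Psi(t)\|\ls\epsilon
\]
for a real $\vartheta(t)$. By \eqref{ref}, the $n$-particle marginal of $\Psi$ is within $O(\epsilon)$ of $|h_\omega\otimes\phi\ra\la h_\omega\otimes\phi|^{\otimes n}$ in trace norm. This proves Theorem \ref{T1}.
\end{itemize}

\section{The Two-Body Problem in the Trap}\label{S3}

For a multiplier $\mathcal J$ we have
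\begin{equation}\label{gs}
\hh(\mathcal J\Psi)=\mathcal J\hh\Psi-2\nabla\mathcal J\cdot D\Psi+(-\Delta\mathcal J+2\omega x\cdot\nabla_x\mathcal J)\Psi .
\end{equation}
The relevant operator on functions of $r_1-r_2$ is therefore $\mathcal A=-2\Delta+2\omega x\cdot\nabla_x$. The solution of $\partial_sp_s=-\mathcal Ap_s$, $p_0=\delta_0$, is
\[
p_s=\frac{\mu_s+\omega}{2\pi\sqrt{8\pi s}}\exp\Bigl(-\frac{\mu_s|x|^2}2-\frac{z^2}{8s}\Bigr),\qquad\mu_s=\frac\omega{e^{4\omega s}-1}\leq\frac1{4s}.
\]
If $\omega s\leq1$, then $\mu_s\sim1/s$. If $1<\omega s\leq\omega\ell^2$, then $\kappa=\omega^{1/2}\geq s^{-1/2}$. In both cases, for $s\leq\ell^2$,
\begin{equation}\label{heat}
|\nabla^jp_s|\ls\frac{s^{-j/2}}{\vol(\sqrt s)}\frac{\la\kappa x\ra^{23}}{\la r/\sqrt s\ra^{23}},\qquad\int\frac{dr}{\la r/\sqrt s\ra^{10}\la\kappa x\ra^4}\ls\vol(\sqrt s),
\end{equation}
and $|\nabla p_s|\leq|r|p_s/4s$.

Let $\Gamma=\int_0^{\ell^2}p_s\,ds$, so that $\mathcal A\Gamma=\delta_0-p_{\ell^2}$, and let $\Gamma_1=\Gamma-(8\pi|r|)^{-1}$. The \emph{core} is the ball $L|r|\leq C_V$, where $C_V\geq1$ bounds the support of $V$. We have $(8\pi|r|)^{-1}=\int_0^\infty p^0_s\,ds$, where $p^0_s$ is the kernel for $\omega=0$. For $s\leq\sigma^2$ the coefficients of $p_s$ and $p^0_s$ agree up to factors $1+O(\omega s)$, so
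\[
|\nabla(p_s-p_s^0)|\ls\omega|r|s^{-3/2}e^{-c|r|^2/s}.
\]
The range $s\geq\sigma^2$ contributes $O(|r|\sigma^{-3})$ to $\nabla\Gamma_1$. Thus $|\nabla\Gamma_1|\ls\omega$ on the core. The same splitting gives $|\Gamma_1(0)|\ls\ell^{-1}+\omega\ell$. Define
\begin{gather*}
c_*=\bigl(1+8\pi\sca L^{-1}\Gamma_1(0)\bigr)^{-1}=1+O(N^{-7/10}),\qquad W=8\pi\sca c_*L^{-1}p_{\ell^2},\\
f(r)=c_*\bigl[f_0(Lr)-8\pi\sca L^{-1}(\Gamma_1(r)-\Gamma_1(0))\bigr],\qquad e=(\mathcal A+V_L-W)f .
\end{gather*}
Outside the core, $f=1-8\pi\sca c_*L^{-1}\Gamma$. Put $\varpi(r)=\la\kappa x\ra^{-100}$ and $\mathfrak g=|f-1|+|r||\nabla f|$.

\begin{lemma}\label{L2}
We have
\begin{gather}
|e|\ls\nu|f-1|+\omega(L|r|)^{-1}\one_{\rm core},\label{e}\\
|f-1|\ls\la Lr\ra^{-1}+\ell/N,\qquad|\nabla f|\ls L\bigl(\la Lr\ra^{-2}+R^{-2}\bigr),\label{f1}\\
|\nabla^jf|\ls\frac{|r|^{2-j}}{L\vol(|r|)}\frac{\la\kappa x\ra^{23}}{\la r/\ell\ra^{20}}\quad\text{outside the core, }j=1,2,\label{f2}\\
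L\!\int\!\mathfrak g\varpi\ls\ell^2,\quad NL\!\int\!\mathfrak g^2\varpi\ls\ell,\quad L\!\int\!|\nabla f|\varpi\ls\ell,\quad L\!\int\!|\nabla f|^2\varpi\ls1.\label{f3}
\end{gather}
\end{lemma}

\begin{proof}
Outside the core, $(\mathcal A+V_L)f=W$. Inside it there are three further terms, namely constant multiples of $\omega x\cdot\nabla_x[f_0(Lr)]$, $\omega L^{-1}x\cdot\nabla_x|r|^{-1}$ and $L^{-1}V_L(\Gamma_1-\Gamma_1(0))$. Each is $O(\omega/L|r|)$. This gives \eqref{e}.

In $\Gamma$ and $\nabla\Gamma$, the range $s\leq1/\omega$ contributes $O(|r|^{-1})$ and $O(|r|^{-2})$. The range $1/\omega<s\leq\ell^2$ contributes $O(\omega\ell)$ and $O(\omega)$, by the formula for $p_s$. This gives \eqref{f1}. Integrating the bounds on $\nabla^jp_s$ in $s$ gives \eqref{f2}.

By \eqref{heat} and Minkowski's inequality, the first two integrals in \eqref{f3} are $O(\ell^2)$ and $O(N\ell^4\nu)$ outside the core. The last two follow by summing \eqref{f2} over dyadic shells. The core contributes $O(L^{-2})$, $O(NL^{-2})$, $O(L^{-1})$ and $O(1)$, respectively.
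\end{proof}

Write $r_{ij}=r_i-r_j$, $f_{ij}=f(r_{ij})$ and $\nabla f_{ij}=(\nabla f)(r_{ij})$. The three-body error will be
\[
F=2\nabla f_{12}\cdot(f_{23}\nabla f_{13}-f_{13}\nabla f_{23})+2f_{12}\nabla f_{13}\cdot\nabla f_{23},
\]
which is symmetric in $r_1,r_2,r_3$. Let $\delta_1$ and $\delta_2$ be $1/L$ plus the shortest and the longest side of the triangle, and let $\delta_x=\max|x_i-x_j|$. Then
\begin{equation}\label{F}
|F|\ls\frac1{L^2}\Bigl(\frac{\delta_1^2}{\vol(\delta_1)\vol(\delta_2)}+\frac{\delta_2^2}{\vol(\delta_2)^2}\Bigr)\frac{\la\kappa\delta_x\ra^{46}}{\la\delta_2/\ell\ra^{10}}.
\end{equation}
If $\delta_2\ls\delta_1$, this is immediate from Lemma \ref{L2}. Otherwise let $r_{12}$ be the shortest side. The bracket in $F$ is at most $C|r_{12}|\sup(|\nabla^2f|+|\nabla f|^2)$, with the supremum over the segment from $r_{13}$ to $r_{23}$, and we apply \eqref{f1} and \eqref{f2}.

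\section{The Three-Body Problem at Zero Energy}\label{S4}

We use microscopic coordinates $\xi_j=Lr_j$ modulo translations, so that $\xi\in\R^6$. The pair $(12)$ has the orthonormal coordinates
\[
\eta=(\xi_1-\xi_2)/\sqrt2,\qquad y=\sqrt{2/3}\,\bigl(\xi_3-\tfrac12(\xi_1+\xi_2)\bigr).
\]
In this section $V$ means $V(\sqrt2\eta)$. If a function $u$ is even in $\eta$, we write $u^{(1)}=u,u^{(2)},u^{(3)}$ for its images under cyclic permutations, and $\eta_i$ for the corresponding pair variables. Let $H_3=-\Delta+\sum_iV^{(i)}$ and $G_0=(-\Delta)^{-1}$, whose kernel is $c|\xi-\xi'|^{-4}$. On even functions, $-\Delta_\eta+V$ has finitely many negative eigenvalues $-\lambda_n^2$. Its orthonormal eigenfunctions $d_n$, the dimers, decay exponentially together with their gradients.

We write $L^{2,1}$ for $L^2$ with weight $\la y\ra$. We use the following facts from \cite{AH}. For $g\in L^{2,1}(\R^3)$ and $\lambda>0$, the function $w=(-\Delta-\lambda^2-i0)^{-1}g$ satisfies $\|w\|_{L^2(|y|\leq\rho)}\ls\rho^{1/2}\|g\|_{L^{2,1}}$ for $\rho\geq1$. Moreover, $\operatorname{Im}\la g,w\ra$ is a positive multiple of $\int_{|q|=\lambda}|\hat g|^2$.

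\begin{lemma}\label{L3}
Let $F_0$ be symmetric, with $|F_0|\ls\sum_i\la\eta_i\ra^{-1}\la\xi\ra^{-3}$. There are symmetric functions $u$ and $\zeta\in\dot H^1$ with
\[
H_3u=F_0-\zeta,\qquad H_3\zeta=0,\qquad u=u_0+\sum_{i,n}\bigl(d_n(\eta)w_n(y)\bigr)^{(i)},
\]
such that the following hold uniformly in $F_0$ and $\rho\geq1$.
\begin{itemize}
\item[(a)] $|u|+|\nabla u|\ls1$, and $\rho^{-1}\|u_0\|_{L^2(|\xi|\leq\rho)}+\|\nabla u_0\|_{L^2(\rho\leq|\xi|\leq2\rho)}\ls1$.
\item[(b)] $\hat w_n$ is supported in a fixed annulus, and $g_n=(-\Delta-\lambda_n^2)w_n$ is bounded in $L^{2,1}$. Each derivative of $w_n$ of order $\geq0$ is bounded, and its norm in $L^2(|y|\leq\rho)$ is $O(\rho^{1/2})$.
\item[(c)] $|\zeta|\ls\la\xi\ra^{-4}$ and $\|\nabla\zeta\|_{L^2(\rho\leq|\xi|\leq2\rho)}\ls\rho^{-2}$.
\end{itemize}
In particular, $\zeta=0$ if $V$ has no three-body zero-energy state.
\end{lemma}

\begin{proof}
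\emph{The Faddeev equation.} Let $\mathcal T=\{|\eta|\leq C_V\}$. For $q\in\R^3$ let $G(q)=(-\Delta_\eta+q^2)^{-1}$ and $\mathsf t(q)=V(1+G(q)V)^{-1}$, acting on even functions in $L^2(|\eta|\leq C_V)$. By the two-body hypothesis, the inverse exists at $q=0$. It fails to exist only on the spheres $|q|=\lambda_n$. Choose a radial $\chi_0\in C_c^\infty(\R^3\setminus0)$ equal to $1$ near these spheres. Then
\[
\mathsf t_0(q)=\mathsf t(q)+\sum_n\frac{\chi_0(q)|Vd_n\ra\la Vd_n|}{q^2-\lambda_n^2}
\]
is bounded and Lipschitz. As a Fourier multiplier in $y$, it is thus bounded on $L^2(\mathcal T)$ and on $L^{2,1}(\mathcal T)$. For $\theta$ on $\mathcal T$, even in $\eta$, put
\begin{gather*}
g_n=-\chi_0(-i\nabla_y)\la Vd_n,\theta\ra_\eta,\qquad w_n=(-\Delta_y-\lambda_n^2-i0)^{-1}g_n,\\
\mathsf t\theta=\mathsf t_0\theta+\sum Vd_nw_n,\qquad\Lambda=\mathsf t_0\theta+\sum d_ng_n,\qquad\mathcal S\theta=\sum d_nw_n-G_0\Lambda .
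\end{gather*}
These are defined when $\theta\in L^2$ and $g_n\in L^{2,1}$. Then $G_0\Lambda\in\dot H^1$, by Hardy's inequality in $\eta$. The equation for $d_n$ gives $-\Delta\mathcal S\theta=-\mathsf t\theta$. The identity $V-VG(q)\mathsf t(q)=\mathsf t(q)$ gives $V(\theta+\mathcal S\theta)=\mathsf t\theta$; here the terms with $w_n$ agree on the two sides, and the rest is an identity between bounded multipliers. Consequently
\[
u=G_0F_0+\sum_i(\mathcal S\theta)^{(i)}
\]
solves $H_3u=F_0$ as soon as
\begin{equation}\label{fad}
\theta=\one_{\mathcal T}G_0F_0+\mathcal C\theta,\qquad\mathcal C\theta=\one_{\mathcal T}\bigl[(\mathcal S\theta)^{(2)}+(\mathcal S\theta)^{(3)}\bigr].
\end{equation}

\emph{Compactness.} On $\mathcal T$, the function $(d_nw_n)^{(2)}$ and its gradient decay exponentially. For $\xi\in\mathcal T$, transversality gives $|\xi|+|\xi'|\ls1+|\xi-\xi'|+|\eta_2'|$. The kernel of $\one_{\mathcal T}G_0e^{-c|\eta_2|}$ is therefore bounded by a constant times
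\begin{equation}\label{ker}
e^{-c|\eta_2'|/2}(1+|\xi|+|\xi'|)^{-4}+e^{-c'|\xi|}|\xi-\xi'|^{-4}\one_{|\xi-\xi'|\leq1}.
\end{equation}
The second term defines a compact operator. The first maps $L^2$ to $L^{2,1}$, by Schur's test with $|y|^{-3/2}$, and it is Hilbert--Schmidt on $L^{2,1}$. So $\mathcal C$ is compact on $L^{2,1}$, and $\mathcal C\theta\in L^{2,1}$ whenever $\mathcal S\theta$ is defined.

\emph{The source.} By homogeneity, $|G_0F_0|\ls\la\xi\ra^{-2}$. Hence $\theta_0=\one_{\mathcal T}G_0F_0\in L^2$. The corresponding $g_n$ equals $\int K(\eta',y-y')F_0(\eta',y')\,d\eta'dy'$, where $K$ has Fourier transform $-\chi_0(q)G(q)Vd_n$ in $y$. Since $\chi_0$ vanishes near $0$, $K$ decays rapidly in both variables, and $|g_n|\ls\la y\ra^{-3}$. So \eqref{fad} reduces to
\begin{equation}\label{fad2}
(1-\mathcal C)(\theta-\theta_0)=\mathcal C\theta_0\quad\text{in }L^{2,1}.
\end{equation}
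If \eqref{fad2} is solvable, then (b) holds, and $u_0-G_0F_0$ is bounded in $\dot H^1$. Hardy's inequality, and Caccioppoli's inequality for $G_0F_0$, give the bounds on $u_0$. The $L^2$ norms of $u$ on unit balls are bounded, so elliptic regularity completes (a).

\emph{The kernel.} Let $\theta=\mathcal C\theta\in L^{2,1}$. Then $\zeta=\sum_i(\mathcal S\theta)^{(i)}$ solves $H_3\zeta=0$. Write $\zeta=\zeta_0+\zeta_1$, with $\zeta_0\in\dot H^1$ and $\zeta_1=\sum(d_nw_n)^{(i)}$. Integrating by parts against $\chi(\xi/\rho)$, we obtain
\[
\la\zeta_1,H_3\zeta_1\ra=-\la H_3\zeta_1,\zeta_0\ra=\la H_3\zeta_0,\zeta_0\ra\in\R .
\]
The boundary terms are $O(\rho^{-1/2})$, by Hardy's inequality in $\eta_i$. On the left, the terms involving two different pairs decay exponentially and have a real sum. What remains is $3\sum\la w_n,g_n\ra$. Hence each $\hat g_n$ vanishes on $|q|=\lambda_n$.

The formula with $K$ used above shows that $g_n$ is a Schwartz function, because $\Lambda^{(2)}$ and $(d_nw_n)^{(2)}$ are exponentially concentrated near $\eta_2=0$. So $w_n$ is a Schwartz function too, and $\zeta\in\dot H^1$. If $\zeta=0$, then $\mathsf t\theta=V\zeta=0$, whence $\mathcal S\theta=0$ and $\theta=0$. Thus $\theta\mapsto\zeta$ is an isomorphism of $\ker(1-\mathcal C)$ onto a space $\mathcal Z$ of zero-energy states. In case (i), $1-\mathcal C$ is invertible and the proof is complete.

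\emph{Decay.} The multiplier $\mathsf t_0$ is a smooth function of $|q|\in[0,\infty)$, and it is a symbol of order zero at infinity. Its kernel is therefore $O(|y|^{-4})$ for $|y|\geq1$. Suppose that the $L^2$ norms of $\theta$ on unit balls are $O(\la y\ra^{-b})$, with $b\leq4$. Then the same is true of $\Lambda$. By \eqref{ker}, the exponent for $\theta=\mathcal C\theta$ improves to $\min(b+1,4)$, provided $b\neq3$. Starting from $b=1/2$, we reach $b=4$. It follows that the local $L^2$ norms of $\zeta$ are $O(\la\xi\ra^{-4})$. Elliptic regularity and Caccioppoli's inequality give (c).

Each $\zeta\in\mathcal Z$ is thus an admissible source. If \eqref{fad2} is solvable for this source, then $H_3u=\zeta$, with $u$ as in (a) and (b), and
\[
\|\zeta\|^2=\lim_{\rho\to\infty}\la[H_3,\chi(\cdot/\rho)]\zeta,u\ra=0,
\]
since the two factors have norms $O(\rho^{-3})$ and $O(\rho)$ on the shell. So $\mathcal Z$ injects into the cokernel of $1-\mathcal C$, which has the same dimension. There is therefore a unique $\zeta\in\mathcal Z$, depending boundedly on $F_0$, for which \eqref{fad2} is solvable with the source $F_0-\zeta$.
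\end{proof}

\section{The Quasi-free Reference State}\label{S5}

\subsection{The Condensate}
Let $\Phi=\sqrt N\varphi$ solve
\[
i\partial_t\Phi=\hh\Phi+(W*|\Phi|^2)\Phi,\qquad\varphi(0)=h_\omega\otimes\phi_0 .
\]

\begin{lemma}\label{L4}
We have $\|\varphi-h_\omega\otimes\phi\|\ls\omega^{-1}+N^{-3/5}$. Let $\Phi'$ be $\partial_t\Phi$, or $D^\alpha\Phi$ with $|\alpha|\leq2$. Then, for fixed $m$ and $\alpha'$, the function $\la\omega^{1/2}x\ra^m(\omega^{-1/2}\nabla_x,\partial_z)^{\alpha'}\Phi'$ is $O(L^{1/2})$ in $L^\infty$ and $O(N^{1/2})$ in $L^2$.
\end{lemma}

\begin{proof}
We use the spaces of \cite{BCM}. Write $\varphi=\omega^{1/2}\tilde\varphi(\omega^{1/2}x,z)$ and $\hh_\perp=-\Delta_x+|x|^2-2$. Then
\[
i\partial_t\tilde\varphi=(\omega\hh_\perp-\partial_z^2)\tilde\varphi+(\tilde W*|\tilde\varphi|^2)\tilde\varphi,\qquad\tilde W=8\pi\sca c_*M(x)n_\ell(z).
\]
Here $n_\ell$ is a centered Gaussian probability density of variance $4\ell^2$, and $M=\frac{1+\mu}{2\pi}e^{-\mu|x|^2/2}$ with $\mu=\mu_{\ell^2}/\omega$. Uniformly in $\mu$, $M$ is bounded in $L^1+L^\infty$, and $\la h^2,M*h^2\ra=1/2\pi$.

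Let $\Sigma^m$ be the domain of $(1+\hh_\perp-\partial_z^2)^{m/2}$, with $m$ large. The linear flow is unitary on $\Sigma^m$. By the Leibniz rule and the Young and Sobolev inequalities, the nonlinearity is a uniformly bounded trilinear map on $\Sigma^m$.

The solution $\phi$ of \eqref{NLS} is global and has bounded Sobolev norms on $[0,T]$. Insert $h\otimes\phi$ into the equation. The component of the error along $h$ is $O(\ell^2+|c_*-1|)$ in $\Sigma^m$. The component orthogonal to $h$ is bounded, together with its derivatives in $t$ and $z$. An integration by parts in time shows that its Duhamel integral is $O(1/\omega)$. Gronwall's inequality gives $\|\tilde\varphi-h\otimes\phi\|_{\Sigma^m}\ls\omega^{-1}+N^{-3/5}$.

Next, $\partial_t\tilde\varphi$ solves the linearized equation with bounded data, since $\hh_\perp h=0$. It is therefore bounded in $\Sigma^m$, and by the equation so is $\omega\hh_\perp\tilde\varphi$. In the rescaled variables $D_x$ is $\omega^{1/2}(\nabla_x+x)$, which annihilates $h$. So $D^\alpha\tilde\varphi$ is bounded in every $\Sigma^m$ for $|\alpha|\leq2$. Sobolev's inequality finishes the proof.
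\end{proof}

\subsection{Pair Excitations}
Let $K_2(r,r')=W(r-r')\Phi(r)\Phi(r')$. Let $K_1$ be multiplication by $W*|\Phi|^2$ plus the operator with kernel $W(r-r')\Phi(r)\bar\Phi(r')$. Define the symmetric kernel $k$ by
\begin{equation}\label{ric}
i\partial_tk=(\hh+K_1)k+k(\hh+K_1)^T+K_2+k\bar K_2k,\qquad k(0)=0 .
\end{equation}
Let $\|g\|_m$ be the largest $L^2$ norm obtained by applying at most $m$ of the operators $\sigma D_x,\ell\partial_z$ to $g$. For kernels, define $\|\cdot\|_{{\rm op},m}$ and $\|\cdot\|_{{\rm HS},m}$ in the same way, with up to $m$ such operators in each variable. These norms are invariant under the free flow, because $[D_x,\hh]=2\omega D_x$. Since $\sigma^2\omega\leq1$, they also control $\sigma\nabla_x$ and $\kappa x$. Hence, for $m$ large enough in terms of $m'$,
\begin{equation}\label{sob}
\sup_r\la\kappa x\ra^{m'}|g(r)|\ls\vol(\ell)^{-1/2}\|g\|_m=(\nu L)^{1/2}\|g\|_m .
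\end{equation}

\begin{lemma}\label{L5}
For fixed $m$, and $|\alpha|\leq2$ derivatives in the two variables,
\begin{gather*}
\|k\|_{\rm op}\leq1-c,\qquad\|k\|_{{\rm HS},m}\ls1,\\
\|D^\alpha k\|_{{\rm op},m}\ls\log N,\qquad\|D^\alpha k\|_{{\rm HS},m}\ls(N\nu)^{1/2}\log N .
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{heat}, Lemma \ref{L4} and Schur's test, $K_1$ and $\partial_tK_1$ are bounded for $\|\cdot\|_m$. Likewise $K_2$ and $\partial_tK_2$ are $O(1)$ in $\|\cdot\|_{{\rm op},m}$ and $O((N\nu)^{1/2})$ in $\|\cdot\|_{{\rm HS},m}$.

We have $k=\mathsf v\mathsf u^{-1}$, where $\mathsf u(0)=1$, $\mathsf v(0)=0$ and
\[
i\partial_t\mathsf v=(\hh+K_1)\mathsf v+K_2\mathsf u,\qquad-i\partial_t\mathsf u=(\hh+K_1)^T\mathsf u+\bar K_2\mathsf v .
\]
This system preserves $\mathsf u^*\mathsf u-\mathsf v^*\mathsf v=1$, and $\|\mathsf u\|_{\rm op}\ls1$. So $k$ exists globally and $\|k\|_{\rm op}\leq1-c$. We apply Gronwall's inequality to \eqref{ric}, first with derivatives in one variable and then in both. This gives $\|k\|_{{\rm op},m}\ls1$.

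Let $\hh_{12}=\hh_1+\hh_2+1$. In the coordinates $\bar r=(r_1+r_2)/2$, $r=r_1-r_2$, the operator $\hh_{12}-1$ is a sum of two commuting nonnegative oscillators. By Mehler's formula, the heat kernel of the relative one is $O(1/\vol(\sqrt s))$. Since $\int_0^\infty se^{-s}\vol(\sqrt s)^{-1}ds\ls\omega$, we get
\[
\sup_r\|g(\cdot,r)\|_{L^2(d\bar r)}\ls\omega^{1/2}\|\hh_{12}g\|.
\]
Also $\int\|K_2(\cdot,r)\|_{L^2(d\bar r)}dr\ls L^{-1}(NL)^{1/2}=\omega^{-1/2}$. By duality, $\|\hh_{12}^{-1}K_2\|_{\rm HS}\ls1$. The same argument applies to $\partial_tK_2$ and to scaled derivatives. Gronwall's inequality for $k+\hh_{12}^{-1}K_2$ now gives $\|k\|_{{\rm HS},m}\ls1$.

Differentiating \eqref{ric} in time gives a linear equation for $\partial_tk$, with data $-iK_2(0)$. Hence $\partial_tk$ obeys the same two bounds as $K_2$, and by \eqref{ric} so does $\hh_{12}k$. Finally,
\[
k=\int_0^\infty e^{-s\hh_{12}}(\hh_{12}k)\,ds .
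\]
In either norm, $D^\alpha e^{-s\hh_{12}}$ costs $e^{-s}\min(s^{-|\alpha|/2},\sigma^{-|\alpha|})$, if we increase $m$ by two. The integral of this is $O(\log N)$, since $\omega\leq N^v$.
\end{proof}

\subsection{Projection to $N$ Particles}
On Fock space let $b_r=a_r-\Phi(r)$ and $\mathcal N_b=\int b_r^*b_r\,dr$. Let $\Omega_\Phi$ be the coherent state of $\Phi$, and let $\mathcal G$ be the normalization of $\exp(\frac12\iint k\,b^*b^*)\Omega_\Phi$. With a suitable time-dependent phase, the equations for $\Phi$ and $k$ cancel the parts of $H_W-i\partial_t$ of degree at most two in $b,b^*$. What remains is
\begin{equation}\label{res}
(H_W-i\partial_t)\mathcal G=\iint W(r-r')\,b_r^*\bigl(\Phi(r')b_{r'}^*+\bar\Phi(r')b_{r'}+\tfrac12b_{r'}^*b_{r'}\bigr)b_r\,\mathcal G\,dr\,dr'.
\end{equation}
Since $\|\lambda^{\mathcal N_b/2}e^{\frac12\iint kb^*b^*}\Omega_\Phi\|^2=\det(1-\lambda^2k^*k)^{-1/2}$, Lemma \ref{L5} shows that all moments of $\mathcal N_b$ in $\mathcal G$ are bounded. Let $P_N$ be the projection on $N$ particles, and define
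\[
\Psi=c_N^{-1}P_N\mathcal G,\qquad c_N=(e^{-N}N^N/N!)^{1/2}\sim N^{-1/4}.
\]
Then $\Psi(0)=\psi_{N,\omega}(0)$. The next estimate is a variant of one in \cite{RS,CLS}.

\begin{lemma}\label{L6}
For fixed $n$ and any vector $X$ in Fock space, $\|P_{N-n}X\|\ls c_N\|(\mathcal N_b+1)^{1/2}X\|$.
\end{lemma}

\begin{proof}
Let $\pi_j=\|P_jX\|$. Since $b(\varphi)=a(\varphi)-\sqrt N$, we have
\[
\sqrt N\,\pi_j\leq\sqrt{j+1}\,\pi_{j+1}+\|P_jb(\varphi)X\|.
\]
Iterating $i\leq\sqrt N$ times gives $\pi_{N-n}\ls\pi_{N-n+i}+N^{-1/4}\|b(\varphi)X\|$. Now average over $i$.
\end{proof}

We have $|W|\ls\nu$ and $W^2*|\Phi|^2\ls\nu$. So \eqref{res} and Lemma \ref{L6} give $\|\mathcal E\|\ls\nu^{1/2}$. The second quantization of $1-|\varphi\ra\la\varphi|$ commutes with $P_N$ and with $\mathcal N_b$, and it is at most $\mathcal N_b$. This proves \eqref{ref}.

Since $b_r\mathcal G=b^*(k(r,\cdot))\mathcal G$, we have
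\[
a_{r_1}\cdots a_{r_n}\mathcal G=\Xi(r_1,\dots,r_n)\,\mathcal G,
\]
where $\Xi$ is a sum of products $\Pi$. In each product, every variable occurs in exactly one factor $\Phi(r_i)$, $b^*(k(r_i,\cdot))$ or $k(r_i,r_j)$. For a polynomial in $b^*$, we write $|\cdot|$ for the sum of the $L^2$ norms of its coefficients. By Lemma \ref{L6} and the moment bounds,
\begin{equation}\label{tr}
c_N^{-1}\|P_{N-n}\,\mathcal P\,\mathcal G\|\ls|\mathcal P|
\end{equation}
for every such polynomial $\mathcal P$ of bounded degree. In particular $\|D^\alpha a_{r_1}\cdots a_{r_n}\Psi\|\ls|D^\alpha\Xi|$.

\begin{lemma}[density bound]\label{L7}
Fix $m$ and a set $\mathcal R$ of variables, called roots. For $|\alpha|\leq2$ and $|\alpha'|\leq1$,
\[
\int\sup_{r_j,\,j\notin\mathcal R}\ \prod_j\la\kappa x_j\ra^m\,|(\sigma\nabla)^{\alpha'}D^\alpha\Pi|^2\,dr_{\mathcal R}\ls N^{|\mathcal R|}L^{n-|\mathcal R|}.
\]
If $\alpha=0$, each root which lies in a factor containing $k$ contributes $1$ instead of $N$.
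\end{lemma}

\begin{proof}
We treat each factor separately. For $\Phi$, use Lemma \ref{L4}. For $k$, apply \eqref{sob} in each variable which is not a root. Then use the operator norms in Lemma \ref{L5} if the factor has no root, and the Hilbert--Schmidt norms otherwise. Since $\nu\log^2N\ls1$, the claim follows.
\end{proof}

\section{The Approximate Solution}\label{S6}

\subsection{Kernels}
A \emph{kernel} is a translation invariant function $Y(r_1,\dots,r_n)$. For $\emptyset\neq S\subset\{1,\dots,n\}$ put
\[
\|Y\|_S=(NL^{|S|-1})^{1/2}\Bigl\|L^{n-|S|}\int|Y|\prod_{i<j}\varpi(r_{ij})\,dr_{S^c}\Bigr\|_{L^2},
\]
where the $L^2$ norm is taken over $r_S$ with one variable fixed. Let
\[
\|Y\|_\emptyset=N^{1/2}\|Y\|_{\{1\}},\qquad\|Y\|_\#=\sum_{S\neq\emptyset}\|Y\|_S,\qquad\|Y\|_*=\|Y\|_\#+\|Y\|_\emptyset .
\]
Roughly, $\|Y\|_\emptyset$ bounds the mean of the sum of $Y$ over all $n$-tuples of particles, and $\|Y\|_\#$ bounds its fluctuation.

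An \emph{edge} is a factor $\nabla f_{ij}$ or $e(r_{ij})$. By Lemma \ref{L2}, an edge $E$ satisfies $L\int(|E|+|E|^2)\varpi\ls1$. Attaching a new variable to $Y$ by an edge therefore increases $\|Y\|_*$ by at most a constant factor. More precisely, attach $n+1$ to $m$. If $n+1\notin S$, the new $S$-norm is $O(\|Y\|_S)$. Otherwise it is $O(\|Y\|_{S'})$, where $S'$ is $S$ with $n+1$ replaced by $m$; when $m\notin S$ this is Young's inequality. Lemma \ref{L2} also gives
\begin{equation}\label{edges}
\|e\|_\#+\|\mathfrak g\|_\#\ls N^{-1/10},\qquad\|e\|_*+\|\nabla f\|_*+\bigl\||\nabla f_{12}||\nabla f_{13}|\bigr\|_*\ls N^{7/10}.
\end{equation}
Two edges with a common end are estimated by \eqref{f1}:
\begin{equation}\label{cyc}
|\nabla f_{4i}||\nabla f_{4j}|\ls L\bigl(\la\xi_i-\xi_j\ra^{-2}+R^{-2}\bigr)\bigl(|\nabla f_{4i}|+|\nabla f_{4j}|\bigr).
\end{equation}

We identify a function $m(\xi)$ on $\R^6$ with the kernel $m(Lr)$. By scaling,
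\[
\|L^2m\|_\#\ls N^{1/2}\Bigl(\|m\|_2+L^{-1}\sum_j\Bigl\|\int|m|\,d\xi_j\Bigr\|_2+L^{-2}\|m\|_1\Bigr).
\]
We use this for three classes of functions.
\begin{itemize}
\item If $m$ is supported in $|\xi|\leq2R_1$, then, since $R_1^3\leq L^2$,
\begin{equation}\label{bulk}
\|L^2m\|_\#\ls N^{1/2}\|m\|_2,\qquad\|L^2m\|_*\ls N^{13/20}\|m\|_2 .
\end{equation}
\item A \emph{channel function} satisfies $\|e^{c|\eta|}\la y\ra\la y/R\ra m\|_2\ls1$. By Cauchy--Schwarz,
\begin{equation}\label{chan}
\|L^2m\|_\#\ls N^{1/2}\|m\|_2+\omega^{-3/4},\qquad\|L^2m\|_*\ls N^{1/2}.
\end{equation}
\item A \emph{wave} is a function $w(y)$ with Fourier support in a fixed annulus and with $\|\la y/R\ra^2w\|_2\ls R^{1/2}$. Then $\|w\|_1\ls R^2$, and $w$ is the divergence of a vector of waves. Call a pair \emph{near} if $L|r_{ij}|\leq N^{1/10}$. A \emph{dimer kernel} $\mathsf d$ is a finite sum of products $d(\eta)w(y)$, where $w$ is a wave, $|d|\ls e^{-c|\eta|}$, and $d$ vanishes unless $(12)$ is near. Then
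\begin{equation}\label{dim}
\|L^2\mathsf d\|_{\{1,2,3\}}\ls(NR)^{1/2},\qquad\|L^2\mathsf d\|_{\{1,2\}}\ls N^{1/2}R^2/L\leq N^{1/2}(NR)^{1/2}.
\end{equation}
\end{itemize}

Let $F_0=L^{-2}F\,\one_{|\xi|\leq R_1}$. By \eqref{F}, this is an admissible source for Lemma \ref{L3}. We let $u$ and $\zeta$ be as in that lemma. We claim that
\begin{equation}\label{tail}
\|F-L^2F_0\|_\#+\bigl\|L^2\zeta\,\one_{R_1\leq|\xi|\leq2R}\bigr\|_\#\ls N^{-1/20}\log N .
\end{equation}
The second term is present only in case (ii), and there it also obeys \eqref{F}. Decompose dyadically in $\delta_1\leq\delta_2$. The bracket in \eqref{F} is at most $2\delta_2^2\vol(\delta_1)^{-1/2}\vol(\delta_2)^{-3/2}$. A ball of radius $\delta$ has measure $O(\vol(\delta)\la\delta/\ell\ra^2)$ for the weight $\la\kappa x\ra^{-4}$. So one dyadic piece has norm at most
\[
CN^{1/2}\delta_2^2\Bigl(1+\frac1{L\vol(\delta_2)}\Bigr)\la\delta_2/\ell\ra^{-6}.
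\]
Summing over $\delta_2\gtrsim R_1/L$ gives $CN^{1/2}(\ell^2+R_1^{-1})\log N$, which proves \eqref{tail}.

\subsection{The Three-Body Corrector}
Let $\chi_1$ be a radial Schwartz function with $\chi_1(0)=1$ and compact Fourier support. Define
\begin{gather*}
Z=\sum_nd_n(\eta)\chi(4N^{-1/10}\eta)\,w_n(y)\chi_1(y/R),\qquad\tilde u=u-\sum_i(Zf_{13}f_{23})^{(i)},\\
B=\chi(\xi/R_1)\tilde u,\qquad u^\sharp=B+\sum_i(Zf_{13}f_{23})^{(i)}.
\end{gather*}
Then $Z$ and $\nabla_\xi Z$ are dimer kernels, and $u^\sharp$ is bounded and Lipschitz in $\xi$. By \eqref{f1}, on $|\xi|\leq2R_1$ the function $1-\chi\chi_1f_{13}f_{23}$ and its $\xi$-gradient are $O(\la\eta\ra^6\la y\ra^{-1})$. So $\tilde u-u_0$ is bounded in $H^1(|\xi|\leq2R_1)$. Lemma \ref{L3}(a) gives
\begin{equation}\label{B}
\|B\|_2\ls R_1,\qquad\|\nabla_\xi B\|_2\ls\log N,\qquad\|[\Delta,\chi(\cdot/R_1)]\tilde u\|_2\ls R_1^{-1}.
\end{equation}
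Let $\xi_\perp\in\R^4$ be the transverse part of $\xi$. In microscopic units, \eqref{gs} leads to the operator
\[
\mathcal H=H_3+2R^{-2}\xi_\perp\cdot\nabla-L^{-2}(W_{12}+W_{13}+W_{23}).
\]

\begin{lemma}\label{L8}
There are a dimer kernel $\mathsf d$ and a kernel $Y$ with $\|Y\|_\#\ls\epsilon$ such that
\[
L^2\mathcal Hu^\sharp-F=L^2R^{-1}\sum_i(\mathsf df_{13}f_{23})^{(i)}+Y-L^2\chi(\xi/R)\zeta .
\]
\end{lemma}

\begin{proof}
We first show that $\mathcal H(Zf_{13}f_{23})=R^{-1}\mathsf df_{13}f_{23}+m$, where $m$ is a channel function. The operator $-\Delta+V^{(1)}$ turns $d_nw_n$ into $d_ng_n$, which we put into $m$. The following terms are $R^{-1}$ times dimer kernels: derivatives of the two cutoffs in $Z$, the term $R^{-2}\xi_\perp\cdot\nabla Z$, and $L^{-2}W_{12}Z$. Every other term contains an edge $(13)$ or $(23)$. By \eqref{e} and \eqref{f1}, such an edge gains a factor $\la\eta\ra^2\la y\ra^{-2}+R^{-2}$, apart from the locally square integrable singularity of $e$. These terms are channel functions, by Lemma \ref{L3}(b).

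With $\chi'=\chi(\xi/R_1)$, the identity of the lemma now holds with
\begin{align*}
L^{-2}Y={}&[\mathcal H,\chi']\tilde u+\chi'(\mathcal H-H_3)u-\chi'R^{-1}\sum(\mathsf df_{13}f_{23})^{(i)}\\
&+(1-\chi')\sum m^{(i)}+(F_0-L^{-2}F)+(\chi(\xi/R)-\chi')\zeta .
\end{align*}
The first line is supported in $|\xi|\leq2R_1$. By \eqref{B} and Lemma \ref{L3}, its $L^2$ norm is $O(R_1^{-1}+R^{-2}R_1^{3/2}+R^{-1/2})$. Also $\|(1-\chi')m\|_2\ls R_1^{-1}$. We conclude by \eqref{bulk}, \eqref{chan} and \eqref{tail}, since $(N/R)^{1/2}=\omega^{-1/4}$.
\end{proof}

\subsection{The Cutoff}
Let $J=\prod_{i<j}f_{ij}$. For a set $E$ of pairs, $J^E$ is the product with these factors omitted. For a set $I$ of particles, $J^I$ omits all pairs inside $I$. Define
\[
\mathcal J=J+\sum_{|I|=3}u^\sharp_IJ^I .
\]
This function can be as large as $e^{cN^2}$, so we must cut it off. Let $\mathsf q=(1-\chi(2N^{-1/10}Lr))\log f$, and put
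\[
Q=\sum_{i<j}\mathsf q(r_{ij}),\qquad c_Q(t)=\tfrac12\iint\mathsf q(r-r')|\Phi(r)|^2|\Phi(r')|^2\,dr\,dr' .
\]
Then $|\partial_tc_Q|\ls N\ell^2$. For $j=1,2$, let $\mathcal O_j$ be the set of times and configurations such that
\[
|Q-c_Q|\leq j,\qquad\#\{\text{pairs with }L|r_{il}|\leq(3-j)N^{1/10}\}\leq M,\qquad\sum|u_I^\sharp|\leq jN^{1/40}.
\]
All functions involved have polynomially bounded Lipschitz constants. By mollification, there is a symmetric $\Theta$ with values in $[0,1]$, equal to $1$ on $\mathcal O_1$ and supported in $\mathcal O_2$, whose first and second derivatives are $O(N^C)$. The exponent $C$ does not depend on $M$. On $\mathcal O_2$ we have $e^{-c_Q}|J^E|\ls1$ whenever $E$ has bounded size.

The estimates below use the following quantity. Let $Y$ be a product of kernels $Y^1,\dots,Y^p$ in disjoint groups of variables. For a set $S$ of variables put
\[
\mathcal I_S(Y)=\Bigl\|\,\Bigl|\int Y\prod_{j\notin S}\bar\Phi(r_j)\,D^\alpha\Xi\,dr_{S^c}\Bigr|\,\Bigr\|_{L^2(dr_S)}.
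\]
Choose one root in each group, lying in $S$ if possible. Apply Lemma \ref{L7}, and bound $\bar\Phi$ in $L^\infty$ at the other variables. A root outside $S$ is integrated against $\bar\Phi$ by Cauchy--Schwarz. With $S_i$ the part of $S$ in the $i$-th group, we obtain
\begin{equation}\label{IS}
\mathcal I_S(Y)\ls\prod_i\|Y^i\|_{S_i}.
\end{equation}
There is an improvement when $\alpha=0$ and $S_i=\emptyset$. Consider the terms of $\Xi$ in which some variable of the $i$-th group lies in a factor containing $k$. Placing the root at that variable replaces $\|Y^i\|_\emptyset$ by $\|Y^i\|_{\{1\}}$.

Now let $\hat Y=\int Y\prod a^*_{r_j}\prod a_{r_j}$ and $c_Y=\int Y\prod|\Phi(r_j)|^2$. Expand $a^*=\bar\Phi+b^*$, and let $S$ be the set of variables which carry $b^*$. Subtracting $c_Y$ removes exactly the terms to which the improvement does not apply. With colons denoting normal order, \eqref{tr} gives
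\begin{equation}\label{cent}
\Bigl\|:\!\prod_i(\hat Y^i-c_{Y^i})\!:\Psi\Bigr\|\ls\prod_i\|Y^i\|_\#.
\end{equation}

\begin{lemma}\label{L9}
We have $\|(Q-c_Q)\Psi\|\ls N^{-1/10}$. For every $C'$ there is an $M$ such that $\|\one_{\mathcal O_1^c}\Psi\|\ls N^{-C'}$.
\end{lemma}

\begin{proof}
By Lemma \ref{L2},
\[
|\mathsf q|\ls N^{-1/10},\qquad L\int|\mathsf q|\varpi\ls N^{-3/5},\qquad NL\int\mathsf q^2\varpi\ls N^{-1/5}.
\]
Let $Y$ be the product of $\mathsf q$ over a connected multigraph with $j\geq2$ edges. Then $\|Y\|_\emptyset\ls N^{-j/10}$. For two vertices this follows from the first and third bounds. For more vertices, use the second bound on a spanning tree and the first on the other edges. The square $\|Y\|_S^2$ is an integral of the same kind, for two copies of the graph glued along $S$. So $\|Y\|_\#\ls N^{-j/10}$, also for $j=1$.

Normal ordering writes $(Q-c_Q)^p$ as a sum of products $:\!\prod X_i\!:$ with $p$ edges in total. Each $X_i$ is either $Q-c_Q$, or $\hat Y$ for a connected multigraph with at least two edges. Write $\hat Y=(\hat Y-c_Y)+c_Y$ and apply \eqref{cent}. This gives $\|(Q-c_Q)^p\Psi\|\ls N^{-p/10}$ for each fixed $p$.

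If the second condition in $\mathcal O_1$ fails, the close pairs contain a forest with $p=\lfloor\sqrt M/2\rfloor$ edges. By Lemma \ref{L7}, with one root in each tree, the expected number of such forests is $O((N^{13/10}L^{-2})^p)=O(N^{-7p/10})$.

Finally, $u^\sharp$ is bounded, and
\[
L\int|u^\sharp|\,dr_3\ls\frac{R_1^3+R^2}{L^2}\ls1,\qquad NL^2\int|u^\sharp|\,dr_2dr_3\ls\frac{N(R_1^4+R^2)}{L^4}\ls1 .
\]
Expand $(\sum|u^\sharp_I|)^p$. In each connected component, order the triples so that each meets an earlier one, and integrate them in reverse order using Lemma \ref{L7}. This shows that all moments of $\sum|u_I^\sharp|$ are bounded. Chebyshev's inequality completes the proof.
\end{proof}

\subsection{Sums of Kernels with Jastrow Factors}
The next lemma handles the nodes of $f$, which are present when $V$ binds dimers. We write $\hat\Theta=\Theta e^{-c_Q}$.

\begin{lemma}\label{L10}
Let $Y$ be a product of one or two kernels, let $E$ be a set of pairs of its variables, and let $|\alpha|\leq1$. Summing over tuples $I$ of distinct particles, put
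\[
\mathcal X=\hat\Theta\sum_IY_IJ^{E(I)}D_I^\alpha\Psi .
\]
For $E'\subset E$, let $C(E')$ be the set of variables occurring in $E'$, and let
\[
Y^{E'}=Y\prod_{E'}\one_{\rm near}\prod_{E\setminus E'}\frac{1-\one_{\rm near}}f .
\]
Then
\begin{equation}\label{master}
\|\mathcal X\|\ls\sum_{E'\subset E}\ \sum_{S\supset C(E')}\mathcal I_S(Y^{E'})\ls\prod_i\|Y^i\|_* .
\end{equation}
After subtracting $c\,\hat\Theta J\Psi$ for a suitable number $c$, the constant term of the polynomial in $\mathcal I_\emptyset$ can be omitted. In particular, for a single kernel and $\alpha=0$,
\begin{equation}\label{master2}
\|\mathcal X-c\,\hat\Theta J\Psi\|\ls\|Y\|_\#,\qquad|c|\ls\|Y\|_\emptyset .
\end{equation}
\end{lemma}

\begin{proof}
We have $f\geq1/2$ on pairs which are not near, and $YJ^E=\sum_{E'}Y^{E'}J^{E'}$. Fix $E'$ and let $C=C(E')$. The bounded multiplier $\hat\Theta J^{E'}$ depends only on the particles assigned to $C$. On $\mathcal O_2$, only a bounded number of these assignments give a nonzero term. By Cauchy--Schwarz, the squared norm of this part of $\mathcal X$ is at most a constant times
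\[
\int dr_C\,\Bigl\|\int Y^{E'}\prod_{j\notin C}a^*_{r_j}\;D^\alpha\prod_ja_{r_j}\Psi\,dr_{C^c}\Bigr\|^2 .
\]
Expand $a^*=\bar\Phi+b^*$, and use \eqref{tr} and \eqref{IS}. The set $S=\emptyset$ occurs only for $E'=\emptyset$, where the multiplier is $\hat\Theta J$. For \eqref{master2}, apply \eqref{cent} to that part.
\end{proof}

\begin{lemma}\label{L11}
There is a number $c$ with $|c|\ls N\ell^2$ such that
\[
\Bigl\|\hat\Theta\sum_{i<j}J^{ij}\nabla f_{ij}\cdot(D_i-D_j)\Psi-c\,\hat\Theta J\Psi\Bigr\|\ls N^{-1/10}\log N .
\]
\end{lemma}

\begin{proof}
We apply Lemma \ref{L10} with $n=2$. In the coordinates $(\bar r,r)$, the function $\Xi$ is even in $r$, and $D_1-D_2=2e^{-\omega|x|^2/4}\nabla_re^{\omega|x|^2/4}$. Hence
\begin{equation}\label{tay}
(D_1-D_2)\Xi(\bar r,r)=\tfrac12\int_0^1e^{-(1-\tau^2)\omega|x|^2/4}\bigl[(D_1-D_2)^2\Xi\bigr](\bar r,\tau r)\,r\,d\tau .
\end{equation}
By Lemma \ref{L7}, its norm in $L^2(d\bar r)$ is $O(|r|(NL)^{1/2}\varpi(r))$. Since $|r||\nabla f|\leq\mathfrak g$, Minkowski's inequality gives $\mathcal I_S\ls\|\mathfrak g\|_\#$ for $S\neq\emptyset$. It also bounds the constant term for $S=\emptyset$ by $CNL\int\mathfrak g\varpi\ls N\ell^2$.

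The other terms for $S=\emptyset$ contain a factor $b^*(k)$. For fixed $r$ and $\tau$, their coefficients have the form
\[
\int\bar\Phi(r_1)\bar\Phi(r_2)\,D^\alpha\Phi'(\bar r\pm\tfrac\tau2r)\,D^{\alpha'}k(\bar r\mp\tfrac\tau2r,\cdot)\,d\bar r,
\]
where $\Phi'$ is $\Phi$ or the $L^2$-valued function $r'\mapsto k(r',\cdot)$. The norm of this expression is at most
\[
CL\varpi(r)\,\|D^\alpha\Phi'\|_{L^2}\|D^{\alpha'}k\|_{\rm op}\ls L\varpi(r)N^{1/2}\log N .
\]
Integrating against $\mathfrak g$ gives $CN^{1/2}\ell^2\log N$.
\end{proof}

\subsection{Proof of Theorem \ref{T3} when $\zeta=0$}\label{S65}
Let $\tilde\Psi=\hat\Theta\mathcal J\Psi$. By Lemma \ref{L7}, $\Psi$ is bounded by $N^C$ in $H^2$ and in the domain of $\sum\hh_j$. On $\mathcal O_2$, the functions $\mathcal J$ and $\nabla\mathcal J$ are bounded, and $\Delta\mathcal J$ has at most Coulomb singularities. So $\tilde\Psi$ lies in the domain of $H$.

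\subsubsection*{Derivatives of the cutoff} These terms are bounded by $N^C(\one_{\mathcal O_1^c}|\Psi|+|\nabla\Theta||\nabla\Psi|)$. An integration by parts gives
\[
\||\nabla\Theta|\nabla\Psi\|^2\ls N^C\|\one_{\mathcal O_1^c}\Psi\|\|\Psi\|_{H^2}.
\]
By Lemma \ref{L9}, we can choose $M$ so that these terms are $O(N^{-1})$.

\subsubsection*{The remaining terms} By \eqref{gs},
\begin{equation}\label{exp}
\begin{split}
(H-i\partial_t)(\mathcal J\Psi)={}&\mathcal J\mathcal E+\sum_{i<j}J^{ij}\bigl(e_{ij}-2\nabla f_{ij}\cdot(D_i-D_j)\bigr)\Psi\\
&+\sum_{|I|=3}(L^2\mathcal Hu^\sharp-F)_IJ^I\Psi+\text{Rem}.
\end{split}
\end{equation}
To describe $\text{Rem}$, write $u^\sharp_IJ^I$, for $I=\{1,2,3\}$, as $BJ^I$ plus three terms like $ZJ^{12}$. With $U=B$ or $U=Z$, the terms of $\text{Rem}$ are constant multiples of
\begin{itemize}
\item[(A)] $\nabla_{r_m}U\cdot D_m\Psi$ and $\nabla_{r_m}U\cdot\nabla f_{ml}\,\Psi$, with $m\in I$ and $l\notin I$;
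\item[(B)] $U\,\nabla f_{jl}\cdot D_j\Psi$, $\ U\,e_{jl}\Psi$ and $U\,\nabla f_{jl}\cdot\nabla f_{jl'}\Psi$, where in the last two some index lies outside $I$.
\end{itemize}
The edges come from factors which are present in $J^I$ or $J^{12}$, respectively. Each term is multiplied by the remaining Jastrow factors, so Lemma \ref{L10} applies to it.

First, $\|\hat\Theta\mathcal J\mathcal E\|\ls N^{1/40}N^{-1/20}\leq\epsilon$. The terms with $e$ and $\nabla f$ in the first line of \eqref{exp} are handled by \eqref{edges}, \eqref{master2} and Lemma \ref{L11}. The kernel $Y$ of Lemma \ref{L8} is handled by \eqref{master2}. After multiplication by $\hat\Theta$, these terms sum to $c_1\hat\Theta J\Psi+O(\epsilon)$, with $|c_1|\ls N^{1/2}$.

\subsubsection*{Terms with $B$} By \eqref{bulk} and \eqref{B},
\[
\|B\|_*\ls N^{-4/5},\qquad\|\nabla_rB\|_*\ls N^{-1/3}.
\]
There are three possibilities for the edges.
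\begin{itemize}
\item They attach new variables one at a time. This costs a constant.
\item They form a separate kernel. This costs $N^{7/10}$, by \eqref{edges}.
\item They join one new variable to two members $i,j$ of $I$. By \eqref{cyc}, this leaves the kernel $L\la\xi_i-\xi_j\ra^{-2}B$ with one edge attached. By Hardy's inequality, this kernel obeys the same bound as $\nabla_rB$.
\end{itemize}
So all these terms are $O(N^{-1/10})$, by \eqref{master}.

\subsubsection*{Terms with $Z$ and $\mathsf d$} The pair $(12)$ is near, so $S\supset\{1,2\}$ in \eqref{master}. Let $A$ be the set of variables connected to $3$ by edges.

Suppose that $A$ contains $1$ or $2$. Then the term is of type (B). It contains an edge $(13)$ or $(23)$, or else \eqref{cyc} applies with $\{i,j\}=\{1,3\}$ or $\{2,3\}$. Its kernel is at most $L$ times a channel function, with at most one edge attached. By \eqref{chan}, the term is $O(N^{1/2}/L)$.

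Suppose now that $A$ contains neither $1$ nor $2$. If $S$ meets $A$, we remove the edges one at a time and arrive at the $\{1,2,3\}$-norm of a dimer kernel. Two edges joining a new variable to both $1$ and $2$ cost a factor $L$, by \eqref{cyc}.

If $S$ does not meet $A$, we use the oscillation of the wave. Write the wave as a divergence, and integrate by parts in $\mathcal I_S$ with respect to a common translation of the variables in $A$. The edges and the extra factors in $Y^{E'}$ are invariant under this translation. So the derivative falls on $\bar\Phi$ or $D^\alpha\Xi$, and by Lemmas \ref{L4} and \ref{L7} we gain $(L\sigma)^{-1}\leq N^{-7/10}$. Removing the edges now leads to the $\{1,2\}$-norm of a dimer kernel.

In both cases, \eqref{dim} bounds the term by $L^{-2}(NR)^{1/2}$ times a prefactor. The prefactor is $L^2/R$ for the term in Lemma \ref{L8}. It is $O(L)$ for type (A), and for two edges joined to $1$ and $2$. It is $O(N^{7/10})$ otherwise. Since $R\leq L$, the total is $O((N/R)^{1/2})=O(\omega^{-1/4})$.

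\subsubsection*{Conclusion} The same estimates without edges give $N^{7/10}\|\hat\Theta(\mathcal J-J)\Psi\|\ls\epsilon$. Therefore
\[
(H-i\partial_t)\tilde\Psi=(c_1+i\partial_tc_Q)\tilde\Psi+O(\epsilon).
\]
By Lemmas \ref{L7} and \ref{L9}, outside a set of probability $O(N^{-7/10})$ the configuration lies in $\mathcal O_1$ and has no near pair. There $\hat\Theta J=e^{Q-c_Q}$. Since $\hat\Theta J$ is bounded, Lemma \ref{L9} gives $\|\hat\Theta J\Psi-\Psi\|\ls N^{-1/10}$. This proves Theorem \ref{T3} when $\zeta=0$, and in particular in case (i). \qed

\section{The Trap Detunes Zero-Energy Trimers}\label{S7}

Assume (ii). In \S\ref{S65} we used $\zeta=0$ only to discard the last term in Lemma \ref{L8}. We now cancel that term. Three free atoms have transverse energy $6\omega$, while a trimer has $2\omega$. In microscopic units the difference is $4R^{-2}$, which suggests the corrector
\[
\zeta^\sharp=-\tfrac14R^2e^{|\xi_\perp|^2/2R^2}\chi(\xi/R)\,\zeta .
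\]
Conjugation by the exponential turns $H_3+2R^{-2}\xi_\perp\cdot\nabla$ into $H_3+R^{-4}|\xi_\perp|^2-4R^{-2}$. By Lemma \ref{L3}(c),
\begin{equation}\label{zs}
\bigl\|(H_3+2R^{-2}\xi_\perp\cdot\nabla)\zeta^\sharp-\chi(\xi/R)\zeta\bigr\|_2\ls R^{-1},\qquad\|\zeta^\sharp\|_2+\bigl\||\xi|\nabla\zeta^\sharp\bigr\|_2\ls R^2 .
\end{equation}
We keep the other atoms away from the trimer. Let $\bar z_I$ be the mean of the $z$-coordinates in $I$, and put
\[
\chi_I=\prod_{l\notin I}\Bigl(1-\chi\bigl(\tfrac1{10}\omega^{1/2}(z_l-\bar z_I)\bigr)\Bigr),\qquad\tilde\Psi=\hat\Theta\Bigl(\mathcal J+\sum_{|I|=3}\zeta^\sharp_I\chi_IJ^I\Bigr)\Psi .
\]
The new multiplier and its gradient are polynomially bounded on $\mathcal O_2$, so derivatives of $\Theta$ remain negligible.

Write $X\preceq X'$ if $X\ls N^CX'$ with an absolute exponent $C$. We can now sum over tuples by the triangle inequality, and so we fix $I=\{1,2,3\}$. We have $\kappa=\omega^{1/2}$. For each fixed tuple, Lemma \ref{L7} gives the following rules for $L^2$ norms.
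\begin{itemize}
\item A function $m(\xi)$ of the triple contributes $\preceq L^{-2}\|m\|_2$. Thus $\zeta^\sharp$ contributes $\preceq\omega^{-1}$.
\item An edge which attaches a new variable contributes $\preceq1$, and so does a separate kernel made of edges.
\item The indicator of $|z_l-\bar z_I|\ls\omega^{-1/2}$ contributes $\preceq\omega^{-1/4}$.
\end{itemize}
We apply $H-i\partial_t$ to $\zeta_I^\sharp\chi_IJ^I\Psi$, multiply by $\hat\Theta$, and go through the resulting terms.

\emph{The main term.} By \eqref{zs}, the term $L^2(\mathcal H\zeta^\sharp)\chi_IJ^I\Psi$ cancels the last term of Lemma \ref{L8}. The errors are $\preceq R^{-1}$, $\preceq\omega^{-1}$ from $W$, and $\preceq\omega^{-1/4}$ from $1-\chi_I$.

\emph{Terms of type (B).} On the support of $\zeta^\sharp_I\chi_I$, an edge $\nabla f_{ml}$ with $m\in I$ and $l\notin I$ is bounded, by \eqref{f1}. So these terms are $\preceq\omega^{-1}$.

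\emph{Derivatives of $\chi_I$.} Each derivative costs $\omega^{1/2}$, and at least one indicator appears. These terms are $\preceq\omega^{-1}\cdot\omega\cdot\omega^{-1/4}$. There is no term $\nabla\zeta^\sharp\cdot\nabla\chi_I$, because $\sum_{m\in I}\nabla_{r_m}\zeta^\sharp=0$ and $\chi_I$ depends on the triple only through $\bar z_I$.

\emph{Terms of type (A).} The same identity lets us replace $D_m$ by $D_m-D_1$, and $\nabla\log f_{ml}$ by $\nabla\log f_{ml}-\nabla\log f_{1l}$. In the first case, \eqref{tay} holds with the third variable as a parameter, which we take as the root. It gains a factor $|r_{m1}|$. In the second case, \eqref{f1} and \eqref{f2} bound the difference by $C|r_{m1}|\omega^{1/2}\la\kappa x_{1l}\ra^{23}$. By the last bound in \eqref{zs}, these terms are $\preceq\omega^{-1}$ and $\preceq\omega^{-1/2}$.

\emph{The term with $\mathcal E$.} The right side of \eqref{res} is a polynomial in $b^*$ applied to $\mathcal G$, with coefficients built from $W$, $\Phi$ and $k$. The scaled derivatives of $W$ are bounded. By Lemmas \ref{L4} and \ref{L5}, the coefficients therefore have norm $\preceq1$ for $\|\cdot\|_m$ taken in all variables. By \eqref{sob} and \eqref{tr},
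\[
\int\sup_{r_2,r_3}\|a_{r_1}a_{r_2}a_{r_3}\mathcal E\|^2\,dr_1\preceq L^2 .
\]
Hence $\|\zeta_I^\sharp\mathcal E\|\preceq\omega^{-1}$.

Finally, the new part of $\tilde\Psi$ has norm $\preceq\omega^{-1}$, also after multiplication by $c_1$ or $\partial_tc_Q$. All new errors are thus $\preceq\omega^{-1/4}$. They are $O(N^{-1})$ if $\omega\geq N^{v_0}$ with a large absolute constant $v_0$. This completes the proof of Theorem \ref{T3}. \qed

\appendix
\section{Deducing Theorem \ref{T2} from Theorem \ref{T1}}

Let $P^\perp(t)$ be the projection orthogonal to $h_\omega\otimes\phi(t)$, acting on the first particle. It suffices to show that
\[
\sup_{t\leq T}\|P^\perp(t)\psi_{N,\omega}(t)\|\to0 .
\]
This property is preserved by linear combinations of initial data. By unitarity, it is also preserved by norm approximation. The exponential vectors $(g^{\otimes m}/\sqrt{m!})_{m\geq0}$, with $g\perp\phi_0$ a Schwartz function, span a dense subspace of the Fock space. So we may assume that $\Upsilon$ is one of them.

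The product state $(\phi_0+N^{-1/2}g)^{\otimes N}$ has the excitation vector $\binom Nm^{1/2}N^{-m/2}g^{\otimes m}$. By dominated convergence, this tends to $\Upsilon$ in norm. After normalization, the functions $\phi_0+N^{-1/2}g$ are bounded in the Schwartz class and converge to $\phi_0$. Theorem \ref{T1} applies to them with a uniform constant, and the solutions of \eqref{NLS} depend continuously on the data. This proves the claim. \qed

\end{document}
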